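# Strictly local one-dimensional quantum error correction up to the optimal threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

**Two-line voting is a cellular automaton that decodes the Majorana chain with one majority gate per site and no auxiliary memory. Lang and Büchler proved that it succeeds for error probabilities below $3.2\times10^{-6}$, and their simulations suggested a threshold of $1/2$. We prove that the threshold is exactly $1/2$. For every smaller error probability, a chain of length $L$ remains undecoded after $t\le L$ steps with probability at most $CL\exp(-\gamma t^\beta)$, where $\beta=\ln2/\ln5$. Rules with longer wires keep the optimal threshold and bring $\beta$ arbitrarily close to the light cone limit $1$, which none of them attains. The same method shows that a binary cellular automaton solves the density classification problem on the infinite line.**

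## 1 Introduction

An actively corrected quantum memory is scalable only if its decoder is. This makes cellular automata (CA) attractive as decoders, since one small circuit is repeated along the code and communicates only with its neighbors. It is natural to ask how much error tolerance this restriction costs. The simplest test case is the Majorana chain [1], whose decoding problem is that of the repetition code. There a global majority vote tolerates independent errors of any probability $p<1/2$.

Lang and Büchler [2] showed that self-dual CAs can be run on syndrome data alone, and they adapted Toom's two-line voting rule (TLV) [3] to open chains. Their main result bounds the failure probability after $t=\lfloor L^\kappa\rfloor$ steps by $O(L)\exp(-\gamma t^\beta)$, with $\beta=\ln2/\ln35\approx0.19$, provided that $p\lesssim3.2\times10^{-6}$. The proof uses the sparseness argument of Gács [4] in the form given by Taati [5], which requires rare errors. From simulations they expected the true threshold to be $1/2$.

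A similar gap remains for later homogeneous decoders. Paletta et al. [6] prove a positive threshold and an exponent above $0.12$. Lake [7] proves a threshold above $1/29$ and an exponent above $0.27$. Both bounds use a memory per site that grows with $L$. Selub, Bhardwaj and Lake [8] obtain a positive threshold and a positive exponent with constant memory. A threshold of $1/2$ is observed numerically in [7, 8], and Winter, Guedes and Müller [9] give numerical evidence of optimal decoding for an automaton with a size-dependent global reset. Recursive majority voting has threshold $1/2$, but hierarchical decoders of this kind [10] have all length scales built into their rules. To our knowledge, the optimal threshold has not been proved for any fixed, memoryless CA decoder.

The obstacle is a known problem in probability theory. Bušić, Fatès, Mairesse and Marcovici [11] asked whether a binary CA on $\mathbb Z$ can drive every biased Bernoulli configuration to its majority symbol. One of their candidates, the modified traffic rule [12, 13], was shown to do so for $p<0.0017$ [5].

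In this work we close both gaps. The paper proceeds as follows.

In Sec. 2 we define a family of decoders $\mathrm{TLV}_v$, whose first member is the decoder of [2], and state its eroder property.

In Subsec. 3.1 we show that long strings of errors are unlikely for every $p<1/2$, even at late times. We combine the sharp threshold theorem of Friedgut and Kalai [14] with Harris' inequality [15] on a periodic lattice. This combination comes from Bollobás and Riordan's work on percolation [16], and sharp thresholds were applied to majority dynamics in [17]. In Subsec. 3.2 we show that only long strings can stop an error-free region from growing. A single growing droplet then suffices, as in bootstrap percolation [18]. Subsecs. 3.3 and 3.4 turn this into our main result, Theorem 1: the threshold is $1/2$ for all $v$, with $\beta\approx0.43$ for $v=1$ and $\beta\to1$ as $v\to\infty$. In Subsec. 3.5 we show that $\beta=1$ is impossible for these rules.

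Sec. 4 gives the consequence for continuous noise. In Sec. 5 we find a hidden monotonicity in the modified traffic rule and prove that it classifies every density $p\ne1/2$.

## 2 Cellular automata

We first describe the decoders and collect the deterministic properties that we need.

### 2.1 Two-line voting

Errors on the chain are described by a binary vector $\mathbf x$, where $x_i=1$ marks an error. Only the syndromes $x_i\oplus x_{i+1}$ can be measured. Initially the $x_i$ are independent with $\Pr_p(x_i=1)=p$. Decoding has succeeded at time $t$ if $\mathbf x(t)=\mathbf 0$, whereas $\mathbf x(t)=\mathbf 1$ is a logical error.

A CA is *self-dual* if it commutes with flipping all bits. Its correction $x_i(t+1)\oplus x_i(t)$ is then a function of nearby syndromes [2, Lemma 1]. We may therefore work directly with $\mathbf x$.

Group the sites into *rungs* $(u_j,d_j)=(x_{2j-1},x_{2j})$. The $u_j$ form the upper line and the $d_j$ the lower line. A rung is *clean* if both bits vanish.

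**Definition 1.** For an integer $v\ge1$, the automaton $\mathrm{TLV}_v$ is

$$
\begin{aligned}
u_j(t+1)&=\operatorname{maj}\,[\,u_{j-v}(t),\,u_{j-v-1}(t),\,d_j(t)\,],\\
d_j(t+1)&=\operatorname{maj}\,[\,d_{j+v}(t),\,d_{j+v+1}(t),\,u_j(t)\,].
\end{aligned}\tag{1}
$$

For $v=1$ this is TLV. We call the first two inputs of a gate the *parents* and the third the *partner*. Two facts will be used repeatedly:

- **(F1)** Every error has at least one parent in error.
- **(F2)** If the partner of an error is $0$, both parents are in error.

The rule is self-dual and monotone, and information travels at most $v+1$ rungs per step. It also commutes with every bond inversion $i\mapsto2c+1-i$. Such an inversion exchanges the two lines.

### 2.2 Boundary conditions

On a chain of even length $L$ we use the mirrored boundaries of [2]. A state is *unfolded* to $\mathbb Z$ by setting $x_{1-i}=x_i=x_{i+2L}$. Rule (1) preserves these relations, so it induces a local rule $\overline{\mathrm{TLV}}_v$ on $\{1,\dots,L\}$. The decoder of [2] is $\overline{\mathrm{TLV}}_1$.

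### 2.3 Eroder property

Well separated groups of errors are removed independently, in a time proportional to their size. We need the following quantitative version, proved in Appendix A.

**Lemma 1.** *On the infinite chain, let all errors lie in a family of disjoint intervals of at most $\ell$ rungs each. Suppose that any two of these intervals, $I$ and $J$, have at least $3v\min(|I|,|J|)$ rungs between them. Then $\mathbf x(t)=\mathbf 0$ for $t\ge3\ell/2$.*

## 3 Decoding up to the optimal threshold

For $p$ close to $1/2$, the initial errors are far too dense for Lemma 1. We show that the automaton dilutes them within a time that depends on $p$ but not on $L$, and then estimate how fast dilute errors disappear. Until Subsec. 3.4 the chain is infinite.

### 3.1 Absence of long error strings

An event $A\subseteq\{0,1\}^N$ is *increasing* if it is preserved when zeros are changed to ones, and *decreasing* if its complement is increasing. It is *symmetric* if it is invariant under a transitive group of permutations of the coordinates. We use two published results.

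- **Harris' inequality** [15]. Decreasing events satisfy $\Pr_p(A\cap B)\ge\Pr_p(A)\Pr_p(B)$.
- **The Friedgut–Kalai theorem** [14, Theorem 2.1]. There is an absolute constant $c_1>0$ such that, for $A$ increasing and symmetric and $0<\varepsilon<1/2$, the bound $\Pr_p(A)>\varepsilon$ implies $\Pr_{p'}(A)>1-\varepsilon$ whenever $p'-p\ge c_1\ln(1/(2\varepsilon))/\ln N$.

Fix $0<p<1/2$ and put $\theta=(1/2-p)/c_1$. Taking $p'=1/2$ and $\varepsilon=N^{-\theta}/2$ gives, for increasing symmetric $A$,

$$
\Pr\nolimits_{1/2}(A^c)\ge N^{-\theta}\quad\Longrightarrow\quad\Pr\nolimits_p(A)\le N^{-\theta}.\tag{2}
$$

An *$\ell$-string* is a set of $\ell$ consecutive errors on one line.

**Lemma 2.** *Fix $v$, $p<1/2$ and an integer $K\ge1$. For all sufficiently large $\ell$ and each $t\le K\ell$, the probability that $\mathbf x(t)$ contains an $\ell$-string within the rungs $[-K\ell,K\ell]$ is at most $\ell^{-\theta}$.*

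*Proof.* The event depends only on initial rungs within distance $(v+2)K\ell$ of the origin. We may therefore compute its probability on a ring of $K'\ell$ rungs, with $K'=(2v+5)K$. This ring has $N=2K'\ell$ sites.

Let $A$ be the event that an $\ell$-string is present anywhere on the ring at time $t$. It is increasing in the initial state because the rule is monotone. It is symmetric because the bond inversions generate a transitive group.

At $p=1/2$, self-duality implies that each bit vanishes at time $t$ with probability $1/2$. These events are decreasing. By Harris' inequality, the rungs $\ell,2\ell,\dots,K'\ell$ are all clean with probability at least $4^{-K'}$, and in that case there is no $\ell$-string. Hence $\Pr_{1/2}(A^c)\ge4^{-K'}$, which exceeds $N^{-\theta}$ for large $\ell$. Now apply (2). ∎

### 3.2 Growth of clean regions

Lemma 2 leaves open the possibility that short strings survive forever, as they do in the periodic orbits of TLV. However, a large clean region absorbs them. Its zeros on the upper line travel to the right and erase the short strings that they meet on the lower line. The mirror image happens on the left.

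**Lemma 3.** *Let $\ell\ge1$ and $r\ge8v\ell$. Suppose that the rungs $[-r,r]$ are clean at time $t$, and that there is no $\ell$-string in $[-r-3v\ell,\,r+3v\ell]$ at time $t+3\ell$. Then $[-r-v\ell,\,r+v\ell]$ is clean at time $t+4\ell$.*

*Proof.* Set $t=0$. By (F1),

$$
\begin{aligned}
u_j(\tau)&=0\quad\text{for }-r+(v+1)\tau\le j\le r+v\tau,\\
d_j(\tau)&=0\quad\text{for }-r-v\tau\le j\le r-(v+1)\tau .
\end{aligned}
$$

Since $4(v+1)\ell\le r$, the second line gives $d_j(4\ell)=0$ for $-r-v\ell\le j\le0$. The first gives

$$
u_j(\tau)=0\quad\text{for }0\le j\le r+3v\ell,\quad3\ell\le\tau\le4\ell.\tag{3}
$$

Suppose that $d_j(4\ell)=1$ for some $0\le j\le r+v\ell$. Its ancestors $k\le\ell$ generations back are the lower sites $j+vk,\dots,j+(v+1)k$, which all lie in $[0,r+3v\ell]$. By (3), all partners read in these last $\ell$ steps vanish. Repeated use of (F2) shows that all $\ell+1$ ancestors at time $3\ell$ are errors, contrary to the hypothesis.

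This proves the claim for the lower line. The inversion $u_j\leftrightarrow d_{-j}$ gives it for the upper line. ∎

The strings needed to stop a growing region become longer and longer, and their probabilities are summable. This yields the central step.

**Proposition 1.** *Let $v\ge1$, $p<1/2$ and $\varepsilon>0$. There are arbitrarily large integers $s$ such that the rungs $[1,s]$ are all clean at time $s$ with probability at least $1-\varepsilon$.*

*Proof.* Take an integer $r_0\ge8v$, put $t_0=0$, and define

$$
\ell_k=\lfloor r_k/(8v)\rfloor,\qquad r_{k+1}=r_k+v\ell_k,\qquad t_{k+1}=t_k+4\ell_k .
$$

Then $r_k\le16v\ell_k$. Consequently $r_{k+1}\ge\frac{17}{16}r_k$ and $t_k=4(r_k-r_0)/v\le64\ell_k$.

Let $K=67v$, and let $R_k$ be the event that $[-K\ell_k,K\ell_k]$ contains an $\ell_k$-string at time $t_k+3\ell_k$. If $r_0$ is large enough, Lemma 2 gives

$$
\sum_{k\ge0}\Pr\nolimits_p(R_k)\le\Big(\frac{16v}{r_0}\Big)^{\theta}\sum_{k\ge0}\Big(\frac{16}{17}\Big)^{k\theta}\le\frac12 .
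$$

Consider the event that $[-r_0,r_0]$ is initially clean and no $R_k$ occurs. Both conditions are decreasing. Harris' inequality, applied to finitely many $k$ and then in the limit, shows that this event has probability at least $\frac12(1-p)^{4r_0+2}>0$. On this event, Lemma 3 shows inductively that $[-r_k,r_k]$ is clean at time $t_k$ for every $k$.

The Bernoulli measure is ergodic under shifts by one rung. Almost surely, therefore, there is a rung $J$ such that $[J-r_k,J+r_k]$ is clean at time $t_k$ for every $k$. For large $k$ this interval contains $[-\lceil r_k/2\rceil,\lceil r_k/2\rceil]$. By translation invariance, any prescribed interval of $r_k$ rungs is thus clean at time $t_k$ with probability tending to $1$. Since $t_k\le4r_k$, four such intervals cover $[1,t_k]$. Take $s=t_k$ with $k$ large. ∎

### 3.3 Dilute errors

The errors that remain at time $s$ are correlated, so we describe them in a way that does not require independence.

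**Definition 2.** An *$s$-cell* is an interval of rungs $[as+1,(a+1)s]$ with $a\in\mathbb Z$. It is *occupied* if it contains an error. A random configuration is *$(s,\delta,C_0)$-dilute* if, for every $m$, any $m$ prescribed distinct $s$-cells are all occupied with probability at most $C_0\delta^m$.

We call an exponent $\beta$ *admissible* for $v$ if

$$
\beta=\frac{\ln2}{\ln(3v+2)},\qquad\text{or}\qquad\beta=1-\frac3n\ \text{ for an integer }n\ge4\text{ with }25^{n^2}\le v.\tag{4}
$$

**Proposition 2.** *Let $\beta$ be admissible for $v$. There is a $\delta\in(0,1)$, depending only on $v$ and $\beta$, with the following property. For all $s\ge v$ and $C_0\ge1$ there are $C_1,\gamma>0$ such that every $(s,\delta,C_0)$-dilute configuration $\mathbf y$ supported in a fixed interval of $W$ rungs satisfies*

$$
\Pr(\mathbf y(t)\ne\mathbf 0)\le C_1W\exp(-\gamma t^\beta)\qquad\text{for all }t\ge0.
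$$

The proof is in Appendix B. For the first exponent, we merge nearby occupied cells until Lemma 1 applies, and count the patterns that can produce a long interval.

The second exponent has a different origin. For large $v$, an error samples a long stretch of the opposite line during its life. It can survive only if it descends from a densely filled interval, or if that stretch is densely filled. A covering argument then shows that the volume taken up by errors grows very little from one scale to the next.

### 3.4 Finite chains

On the unfolded finite chain, each initial bit appears a bounded number of times in the relevant light cone, and only a bounded number of cells feel a mirror by time $s$. Proposition 1 therefore makes the state at time $s$ dilute, and Proposition 2 applies to it. The details are in Appendix C. We arrive at our main result.

**Theorem 1.** *Let $v\ge1$, let $\beta$ be admissible for $v$, and let $0<p<1/2$. There are constants $C,\gamma>0$ such that, for every even $L$ and every $t\ge0$, the evolution under $\overline{\mathrm{TLV}}_v$ satisfies*

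$$
\Pr\nolimits_p(\mathbf x(t)\ne\mathbf 0)\le C\,L\,\exp\!\big(-\gamma\min\{t,L\}^\beta\big).\tag{5}
$$

*In particular, (5) holds with $\beta=\ln2/\ln5$ for $v=1$, and with any prescribed $\beta<1$ for all sufficiently large $v$.*

At $p=1/2$, self-duality makes $\mathbf 0$ and $\mathbf 1$ equally likely, so the success probability is at most $1/2$. Together with (5), this gives the following.

**Corollary 1.** *The threshold of $\overline{\mathrm{TLV}}_v$ is exactly $1/2$, even if the runtime is limited to $\lfloor L^\kappa\rfloor$ for any fixed $\kappa>0$. For $p<1/2$ and any fixed $a>0$, the failure probability is at most $L^{-a}$ after $O((\ln L)^{1/\beta})$ steps, once $L$ is large.*

For $v=1$, the power of $\ln L$ drops from about $5.13$ in [2] to about $2.32$. For large $v$ it is $1+O(1/\sqrt{\ln v})$. By monotonicity, (5) also holds for independent errors with site-dependent probabilities at most $p$.

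### 3.5 Constraints on the exponent

No local decoder can have $\beta>1$, by the light cone constraint of [2]. The rules studied here stay strictly below this limit.

**Proposition 3.** *Let $\bar\beta=\ln2/\ln(2+\frac1{3v})$. For every $0<p<1$ and every even $L$, the automaton $\overline{\mathrm{TLV}}_v$ converges to $\mathbf 1$ with probability at least $p^{\,56vL^{\bar\beta}}$.*

The proof, in Appendix D, places errors on a Cantor set whose gaps are filled in by the automaton. Such patterns are known for eroders [13] and for other decoders [7, 19, 20].

The best exponent in (5) for the decoder of [2] thus lies between $0.43$ and $0.82$. In particular, the purely exponential decay in $L$ suggested by the simulations in [2] cannot persist for arbitrarily long chains.

## 4 Error correction for continuous noise

Suppose that new independent errors arrive with probability $p$ in every time step, while measurements and classical gates are perfect. Lang and Büchler treat this case by unrolling $D$ steps of the decoder into a pipelined circuit of depth $D$ [2, Sec. 5.2]. The errors of each time step pass through the circuit separately, so the mean time to the first failure is $1/\Pr_p(\mathbf x(D)\ne\mathbf 0)$. The construction works for any self-dual rule, and Theorem 1 gives the following bound.

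**Corollary 2.** *For every $0<p<1/2$ and $D\le L$, the circuit built from $\overline{\mathrm{TLV}}_v$ has mean time to first failure at least $\exp(\gamma D^\beta)/(CL)$.*

Given $\varepsilon>0$, choose $v$ large. Then depth $O((\ln L)^{1+\varepsilon})$ suffices for any polynomial storage time, and depth $L$ gives storage time $\exp(\Omega(L^{1-\varepsilon}))$. The rule does not depend on $p$.

## 5 Density classification on the infinite chain

TLV treats even and odd sites differently, so it does not by itself answer the question of [11], which requires the same rule at every site. We now apply (2) to such a rule.

One step of the *modified traffic* automaton [12, 13] consists of two substeps:

1. **Traffic.** Replace every occurrence of $10$ by $01$.
2. **Filter.** Simultaneously flip the $1$ in every occurrence of $0010$ and the $0$ in every occurrence of $1011$.

This is a translation-invariant binary CA of radius $3$. It commutes with the transformation $x_i\mapsto1-x_{1-i}$.

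**Theorem 2.** *Start the modified traffic automaton on $\mathbb Z$ from a Bernoulli configuration with parameter $p$. Almost surely, every site is eventually constant, with value $0$ if $p<1/2$ and value $1$ if $p>1/2$.*

The rule is not monotone, so (2) does not apply to its bits. Consider instead the *charges*

$$
q_i=x_i+x_{i+1}-1\in\{-1,0,1\}.
$$

Under the traffic substep, these are known to move ballistically and annihilate [21]. Our observation is that the charges evolve monotonically under both substeps. Events about charges are therefore accessible to (2). The proof is in Appendix E.

## 6 Conclusion

For the Majorana chain with independent errors, strict locality costs nothing in threshold. Two-line voting tolerates every $p<1/2$ and finishes in polylogarithmic time. Longer wires bring both the error suppression and the runtime arbitrarily close to their optimal exponents. The sharp threshold argument also settles density classification on $\mathbb Z$.

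These statements are asymptotic. We have not estimated $C$ and $\gamma$ as $p\to1/2$, and the values of $v$ in the second part of (4) are far too large for hardware. The exact exponent of TLV remains open. So does density classification by the Gács–Kurdyumov–Levin rule, for which we know no monotone description.

## Appendix A: Linear erosion

*Proof of Lemma 1.* First let all errors lie in one interval $I=[a,b]$ of $m$ rungs. We claim that at time $t$ the upper errors lie in $I+vt$ and the lower errors in $I-vt$.

Assume this at time $t$. By (F1), the only possible upper error outside $I+v(t+1)$ at the next time is at rung $b+v(t+1)+1$. This site has a vanishing parent and a vanishing partner, so it is not in error. The lower line is symmetric, and the claim follows.

For $t\ge\lfloor m/2\rfloor$ we have $a+v(t+1)>b-vt$. All partners of the upper sites in $I+v(t+1)$ then vanish. By (F2), the interval containing the upper errors loses one site per step from then on, and likewise for the lower errors. All errors are gone at time $\lfloor3m/2\rfloor$.

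For a family of intervals, evolve the errors of each interval separately. Take two intervals, the shorter of length $m$. Both carry errors only while $t\le3m/2-1$. At those times, at least $3vm-2vt\ge2v$ rungs lie between their errors. The inputs of a gate are at most $v+1$ rungs apart, so no gate reads errors from two intervals. By induction on $t$, the full evolution is the union of the separate ones. ∎

## Appendix B: Dilute errors and correction time

Here we prove Proposition 2 for the two exponents in (4).

### B.1 Arbitrary wire length

Let $\alpha=1/\beta=\log_2(3v+2)$, and measure lengths in $s$-cells. The *span* of a set of cells is the length of the smallest interval containing it.

Define *patterns* recursively. A single cell is a pattern. If one pattern lies entirely to the left of another, and the gap between them is less than $3v$ times the smaller span, then their union is a pattern.

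**Span.** A pattern of $m$ cells has span at most $m^\alpha$. Indeed, if its parts have $m_1\le m_2$ cells, its span is inductively at most

$$
m_2^\alpha+(3v+1)m_1^\alpha=m_2^\alpha+(2m_1)^\alpha-m_1^\alpha\le(m_1+m_2)^\alpha .
$$

The last step holds because $(m_1+z)^\alpha-z^\alpha$ increases with $z$.

**Number.** Let $Z_m$ count the patterns of $m$ cells with a given leftmost cell. We claim that $Z_m\le\Lambda^{m-1}m^{-\alpha-2}$, with $\Lambda=40v(3v+2)$. This holds for $m=1$. If the part with fewer cells has $k$ of them, there are at most $3vk^\alpha$ choices for the gap. By induction,

$$
\begin{aligned}
Z_m&\le2\sum_{1\le k\le m/2}3vk^\alpha Z_kZ_{m-k}\\
&\le6v\,\Lambda^{m-2}(m/2)^{-\alpha-2}\sum_{k\ge1}k^{-2}
=4\pi^2v(3v+2)\,\Lambda^{m-2}m^{-\alpha-2}.
\end{aligned}
$$

Since $4\pi^2<40$, the claim follows.

**Merging.** Start with the occupied cells of $\mathbf y$ as intervals. Whenever two intervals $I,J$ have a gap smaller than $3v\min(|I|,|J|)$, replace them by their convex hull and discard the intervals between them. At every stage the intervals are disjoint and cover all errors, and each is the hull of a pattern of occupied cells. The process ends with a family to which Lemma 1 applies.

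If $\mathbf y(t)\ne\mathbf 0$, some final interval has more than $2t/3$ rungs. There is then an occupied pattern of at least $m_0=(2t/(3s))^\beta$ cells. Its leftmost cell has at most $W$ possible positions. With $\delta=1/(e\Lambda)$, we obtain

$$
\Pr(\mathbf y(t)\ne\mathbf 0)\le WC_0\sum_{m\ge m_0}(\Lambda\delta)^m\le2WC_0\,e^{-m_0}.
$$

This proves the proposition for the first exponent. ∎

### B.2 Long wires

Let $n\ge4$, $Q=25^n$, $M=Q^n\le v$ and $\beta=1-3/n$. We begin with a deterministic estimate.

**Lemma 4.** *Let $s\ge v$. If a configuration occupies $N<\infty$ cells of size $s$, then after $Ms$ steps it occupies at most $M^{-\beta}N$ cells of size $Ms$.*

*Proof.*

**Step 1: Comoving positions.** Put $w=v+\frac12$. Assign the *position* $j-wt$ to the upper site $j$ at time $t$, and $j+wt$ to the lower site. The parents of a site at position $z$ have positions $z\pm\frac12$.

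Let $P_t\subset\mathbb R$ be the finite set of positions of errors at time $t$, on either line. Write $U_\rho(P)$ for the closed $\rho$-neighborhood of $P$ and $|\cdot|$ for Lebesgue measure. Define

$$
E_t=U_s(P_0\cup\dots\cup P_t),\qquad e_t=|E_t|.
$$

Then $e_0\le3sN$. By (F1), $P_{t+\tau}\subseteq U_{\tau/2}(P_t)$. Every component of $E_0$ has length at least $2s$, so $e_s\le\frac32e_0$.

**Step 2: Two ways to survive.** Let $s\le t\le Ms$ and $z\in P_t$. We claim that at least one of the following holds:

- **(a)** $[z-t/4,\,z+t/4]\subseteq E_0$.
- **(b)** $E_t$ fills at least $1/12$ of some interval with center $z$ and radius at least $vs$.

By symmetry, assume that the error is on the upper line. Fix a target $\xi$ with $|\xi-z|\le t/4$. We follow a path of errors backward from child to parent, through positions $z_t=z,z_{t-1},\dots,z_0$.

Call step $\tau$, from time $\tau+1$ to $\tau$, *free* if the partner is $0$. By (F2), both parents are then errors, and we choose one closest to $\xi$. Otherwise the step is *blocked*, and we choose any parent in error. Let $h_\sigma$ count the blocked steps among $0,\dots,\sigma-1$.

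Suppose first that, for some target, $h_\sigma>\sigma/4$ for some $\sigma\in[s,t]$. The partner in step $\tau$ has position $z_{\tau+1}+w(2\tau+1)$. These positions increase by more than $2v$ from each $\tau$ to the next. The intervals of radius $v$ around the partners of blocked steps are therefore disjoint, and they lie in $E_t$ because $s\ge v$. For $\tau<\sigma$, their points have distance from $z$ at most

$$
t/2+(2v+1)\sigma\le3v\sigma,
$$

where we used $t\le vs\le v\sigma$ and $v\ge2$. Their total length exceeds $v\sigma/2$. Thus (b) holds with radius $3v\sigma$.

Otherwise, for every target, $h_\sigma\le\sigma/4$ for all $\sigma\in[s,t]$. Fix a target. Let $\sigma$ be the smallest time with $|z_\sigma-\xi|\le\frac12$, or put $\sigma=t$ if there is none. A free step that starts within $\frac12$ of $\xi$ also ends within $\frac12$ of it. Hence every free step among $0,\dots,\sigma-1$ starts farther away and reduces the distance by $\frac12$. A blocked step increases it by at most $\frac12$. Therefore

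$$
|z_0-\xi|\le|z_\sigma-\xi|+h_\sigma-\sigma/2 .
$$

If $|z_\sigma-\xi|\le\frac12$, the right side is at most $(1+\sigma)/2\le s$ for $\sigma<s$, and at most $\frac12$ for $\sigma\ge s$. In the remaining case $\sigma=t$, and it is at most $t/4+t/4-t/2=0$. In all cases $\xi\in U_s(P_0)=E_0$, which proves (a).

**Step 3: Covering.** Any finite family of intervals has a subfamily with the same union that covers no point more than twice. So if a set $E$ fills a fraction at least $\eta$ of each interval, their union has measure at most $2|E|/\eta$. (This is the usual proof of the Hardy–Littlewood maximal inequality on the line.)

Let $s\le t\le\rho\le Ms$. In case (a), $E_0$ fills a fraction at least $t/(4\rho)$ of $[z-\rho,z+\rho]$. In case (b), the interval provided contains $[z-\rho,z+\rho]$. Hence

$$
|U_\rho(P_t)|\le24e_t+8(\rho/t)\,e_0.\tag{6}
$$

**Step 4: Iteration.** For $t=s,Qs,\dots,Q^{n-1}s$, we have $E_{Qt}\subseteq E_t\cup U_{Qt}(P_t)$. By (6),

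$$
e_{Qt}\le25e_t+8Qe_0 .
$$

After $n$ iterations, $e_{Ms}\le25^n(\frac32+\frac Q3)e_0\le Q^2e_0$. Using (6) once more, with $t=\rho=Ms$, gives

$$
|U_{Ms}(P_{Ms})|\le32Q^2e_0\le96Q^2sN .
$$

Suppose that $N'$ cells of size $Ms$ are occupied at time $Ms$. One of the two lines has errors in at least $N'/2$ of them. In the comoving positions of that line, these cells give disjoint intervals of length $Ms$ inside $U_{Ms}(P_{Ms})$. Therefore

$$
N'\le192Q^2N/M\le Q^3N/M=M^{-\beta}N.\qquad∎
$$

We now prove Proposition 2 for the second exponent. Put $G=M^\beta\ge2$ and $B=2^{(2v+3)M}$, and let $\mathbf y$ be $(s,\delta,C_0)$-dilute.

Fix $m$ cells of size $Ms$. Their state at time $Ms$ depends on at most $(2v+3)Mm$ initial $s$-cells. Apply Lemma 4 after deleting all errors outside these $s$-cells. If all $m$ large cells are occupied, at least $Gm$ of the small ones were occupied. A union bound over subsets shows that this has probability at most $C_0(B\delta^G)^m$. Thus $\mathbf y(Ms)$ is $(Ms,B\delta^G,C_0)$-dilute.

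Choose $\delta=1/(eB)$ and iterate. After $k$ rounds, at a time $T_k\le2M^ks$, the configuration is $(M^ks,\,e^{-G^k}/B,\,C_0)$-dilute. By (F1), the errors of each line then lie in a fixed interval of $W+T_k$ rungs. Hence

$$
\Pr(\mathbf y(T_k)\ne\mathbf 0)\le2C_0(W+T_k)\,e^{-G^k}.
$$

For $t\ge2s$, take the largest $k$ with $2M^ks\le t$. Then $G^k\ge(t/(2Ms))^\beta$. Since $\mathbf 0$ is a fixed point,

$$
\Pr(\mathbf y(t)\ne\mathbf 0)\le2C_0(W+t)\exp\!\big[-(t/(2Ms))^\beta\big].
$$

Decreasing $\gamma$ and increasing $C_1$ absorbs the factor $t$ and covers the times $t<2s$. ∎

## Appendix C: Mirrored boundaries

*Proof of Theorem 1.* Take $\delta$ from Proposition 2. Put

$$
b=(2v+3)(4v+6),\qquad\varepsilon=\delta^{2b},
$$

and choose $s\ge v$ from Proposition 1. None of these numbers depends on $L$. Since $\mathbf 0$ is a fixed point, we may assume $t\le L$. By enlarging $C$, we may also assume $t\ge s$.

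The unfolded configuration consists of alternately reflected copies of the chain, each with $L/2$ rungs. Let $\mathcal W$ be the original chain together with $2v+2$ copies on either side. It contains the past light cone of the chain at time $t$. Let $\mathbf y$ be the unfolded state at time $s$ with all errors outside $\mathcal W$ deleted. Then $\mathbf x(t)\ne\mathbf 0$ implies $\mathbf y(t-s)\ne\mathbf 0$.

We show that $\mathbf y$ is dilute. Only cells that meet $\mathcal W$ can be occupied. The state of a cell at time $s$ is determined by the initial state on its *base*, the $2v+3$ cells centered on it. Call a cell that meets $\mathcal W$ *regular* if its base lies within one copy. The copies in $\mathcal W$ are bounded by $4v+6$ mirrors, so at most $b$ cells that meet $\mathcal W$ are not regular.

The initial bits in the base of a regular cell are independent. By Proposition 1, the cell is occupied with probability at most $\varepsilon$. Its base shares random variables with the bases of at most $2(2v+3)$ regular cells in each copy. This makes at most $2b$ cells in total, including itself.

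Among any $m$ cells meeting $\mathcal W$, we can therefore greedily select at least $(m-b)/(2b)$ regular cells that depend on disjoint sets of variables. All $m$ cells are occupied with probability at most

$$
\varepsilon^{(m-b)/(2b)}=\delta^{-b}\delta^m .
$$

So $\mathbf y$ is $(s,\delta,\delta^{-b})$-dilute. Proposition 2 with $W=(4v+5)L/2$, together with $(t-s)^\beta\ge t^\beta-s^\beta$, gives (5). ∎

## Appendix D: Fractal errors

*Proof of Proposition 3.* Put $\lambda=2+\frac1{3v}$, and start from the interval of all $\ell_0=L/2$ rungs. In each round, replace every interval of length $\ell_k$ by its two end pieces of length $\ell_{k+1}=\lceil\ell_k/\lambda\rceil$. The gap between them has length

$$
\ell_k-2\ell_{k+1}\le(\lambda-2)\ell_{k+1}=\ell_{k+1}/(3v).
$$

Continue as long as this gap is positive, and let $k$ be the number of rounds performed.

The stopping condition gives $\ell_k<2\ell_k/\lambda+2$, that is, $\ell_k<2(6v+1)$. By induction, $\ell_j\le\ell_0\lambda^{-j}+2$. If $k\ge1$, then $\ell_{k-1}\ge3$, and so $\lambda^{k-1}\le\ell_0$. In every case $2^k\le2L^{\bar\beta}$. The final pieces therefore contain at most $8(6v+1)L^{\bar\beta}\le56vL^{\bar\beta}$ sites.

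Suppose that all these sites are in error. In the unfolded configuration, every zero then lies in a gap. Each gap is flanked on both sides by pieces at least $3v$ times as long, and these pieces contain only gaps from later rounds. Any two gaps are thus separated by at least $3v$ times the length of the shorter one. By Lemma 1 and self-duality, all zeros disappear. ∎

## Appendix E: The modified traffic rule

*Proof of Theorem 2.* The symmetry $x_i\mapsto1-x_{1-i}$ acts on charges as $q_i\mapsto-q_{-i}$ and exchanges $p$ with $1-p$. It suffices to treat $0<p<1/2$, the case $p=0$ being trivial.

**Step 1: Monotonicity.** After the traffic substep, sites $i,i+1$ read $11$ exactly when previously $x_{i+1}=x_{i+2}=1$ and $(x_{i-1},x_i)\ne(0,0)$. Together with the symmetry, this gives

$$
\begin{aligned}
q_i'=+1&\iff q_{i+1}=+1\text{ and }q_{i-1}\ge0,\\
q_i'=-1&\iff q_{i-1}=-1\text{ and }q_{i+1}\le0.
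\end{aligned}\tag{7}
$$

For the filter substep, we claim that

$$
\begin{aligned}
q_i'=+1&\iff\exists k\in\{0,1,2\}:\ q_{i+k}=+1\text{ and }q\ge0\text{ on }[i-k,i+k],\\
q_i'=-1&\iff\exists k\in\{0,1,2\}:\ q_{i-k}=-1\text{ and }q\le0\text{ on }[i-k,i+k].
\end{aligned}\tag{8}
$$

By symmetry, it is enough to check the first line. We go through the values of $x_ix_{i+1}$.

- The pairs $11$ and $00$ are unchanged, because the filter flips only bits that differ from both neighbors. This agrees with (8).
- The pair $01$ becomes $11$ exactly when $x_{i-1}=x_{i+2}=1$. This is the condition for $k=1$. Here $k=0$ is impossible, and the condition for $k=2$ implies that for $k=1$.
- The pair $10$ becomes $11$ exactly when $x_{i+2}=x_{i+3}=1$ and $(x_{i-2},x_{i-1})\ne(0,0)$. This is the condition for $k=2$. Here $k=0$ and $k=1$ are impossible.

In (7) and (8), the conditions for $+1$ are increasing in $q$, and those for $-1$ are decreasing. The initial charges increase with the initial bits. Hence every $q_i(t)$ is a nondecreasing function of $\mathbf x(0)$.

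**Step 2: Separation of charges.** We claim that

$$
i<j,\quad q_i(t)=+1,\quad q_j(t)=-1\quad\Longrightarrow\quad j-i>2t.\tag{9}
$$

Trace such a pair backward through a filter substep. By (8), there were charges $+1$ at $i+k$ and $-1$ at $j-k'$, with $q\ge0$ on $[i-k,i+k]$ and $q\le0$ on $[j-k',j+k']$. If $j-k'\le i+k$, these sign conditions force $j-k'<i-k$ and $i+k>j+k'$. Adding the two inequalities gives $j<i$, which is false. So the earlier pair has the same order and is no farther apart.

Now trace a pair backward through a traffic substep. By (7), there were charges $+1$ at $i+1$ and $-1$ at $j-1$. Opposite charges are never adjacent, and $j=i+2$ would put both earlier charges on one site. So the order is preserved, and the distance decreases by $2$. Going back $t$ full steps proves (9).

**Step 3: Negative charges are dense.** Let $t$ be large, and consider a ring of odd length $N=28t-1$. Let $A$ be the event that $q(t)\ge0$ on some $2t$ consecutive sites. It is invariant under rotations, and it is increasing by Step 1.

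A configuration on an odd ring cannot alternate, so it has a nonzero charge. At $p=1/2$, symmetry shows that a negative charge exists at time $t$ with probability at least $1/2$. Cover the ring by the 28 arcs $[at+1,(a+1)t]$, $0\le a\le27$. By rotation invariance, each contains a negative charge with probability at least $1/56$. By Harris' inequality, all of them do with probability at least $56^{-28}$. Any $2t$ consecutive sites contain a whole arc, so $\Pr_{1/2}(A^c)\ge56^{-28}$. For large $t$, (2) gives $\Pr_p(A)\le t^{-\theta}$.

On $\mathbb Z$, the charges in $[-9t,11t]$ at time $t$ depend on $26t+2\le N$ consecutive initial bits. With probability at least $1-t^{-\theta}$, therefore, every $2t$ consecutive sites in this interval contain a negative charge. Call this event $H_t$.

**Step 4: Fixation.** On $H_t$, (9) excludes positive charges from $[-9t,9t]$ at time $t$. Let $t\le m\le3t$. By (7) and (8), there is no positive charge in the cone

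$$
\{(j,\tau):\ t\le\tau\le t+m,\ |j|\le3(t+m-\tau)\}.
$$

The same formulas then show that a negative charge at $a$ produces, one step later, a negative charge at each of $a+1,a+2,a+3$ that lies in the cone.

On $H_t$, there is a negative charge at some $i\in[-3m,-m]$ at time $t$. The origin can be reached from $i$ in exactly $m$ moves of length $1$, $2$ or $3$, and such a path stays in the cone. Hence $q_0(t+m)=-1$.

We have shown that, with probability at least $1-t^{-\theta}$, the bit $x_0$ vanishes at all times in $[2t,4t]$. Take $t=2^k$ and apply the Borel–Cantelli lemma. Almost surely $x_0$ is eventually $0$, and by translation invariance so is every site. ∎
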